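\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sot}{\mathbin{\widetilde\otimes}}

\title{Local Mediation and Local Communication on Social Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Agents on a large network can correlate their actions by talking to those nearby, or by obeying a local mediator: a device whose recommendations respond only to nearby private information and are independent across distant regions. Some local mediators cannot be reproduced by communication of any bounded range. We show that in local statistics this advantage vanishes. On every network of bounded degree, amenable or not, and for any independent types, a local mediator can be approximated to any accuracy by communication whose range does not depend on the size of the network. In particular, every finitely dependent process is locally close to a block factor. If distant recommendations may be correlated, the same holds once agents share a public signal. It follows that efficient local correlated equilibria exist only on amenable networks, as conjectured by Hutchcroft, Rospuskova and Tamuz. It also follows that, on a known network with independent inputs, classical local rules match quantum circuits of constant depth in every objective that is an average of local terms.
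\end{abstract}

\section{Introduction}

There are two ways to model the idea that agents on a network correlate their behavior only locally. The first describes a mechanism: agents exchange messages with those who are not too far away. The second describes a constraint: agents may use any correlating device at all, provided that distant groups end up acting independently. We call such a device a local mediator.

Hutchcroft, Rospuskova and Tamuz \cite{HRT} consider both in the context of a pure coordination game. They show that local communication can be nearly efficient exactly when the network is \emph{amenable}, that is, when it can be divided into small communities by cutting few edges. They regard the second model, which leads to their \emph{local correlated equilibria}, as in many ways the better one. They analyze it on cycles, and conjecture that their impossibility theorem extends to it. The difficulty is that a mediator is defined only by what it cannot do. It does not come with the independent random inputs on which their proof is based.

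We ask a more general question. Is there any game between nearby agents, with or without private information, in which a local mediator can deliver payoffs that local communication cannot?

We show that there is not, if one allows an arbitrarily small error and a larger radius of communication. For every local mediator there is a communication protocol under which the joint distribution of types and actions around a typical agent is almost the same (Theorem~\ref{thm:local}). The radius of the protocol depends on the accuracy, the range of the mediator, the maximum degree and the number of types and actions. It does not depend on the size or the geometry of the network. If the mediator is allowed to correlate distant regions, and is only barred from carrying information far, then it can be simulated by local communication together with a public signal (Theorem~\ref{thm:public}).

Consequently, bounds on the payoffs attainable by local communication apply to local mediators too. This proves the conjecture above, with a nearly linear bound (Corollary~\ref{cor:amenable}). Since quantum devices obey the same constraints as our mediators, it also limits what can be gained from entanglement (Corollary~\ref{cor:team}).

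The proof has two steps. We first simulate the mediator by a Lipschitz function of a Gaussian vector. The obstacle is that independence does not survive conditioning, so that the usual sampling algorithms may be extremely sensitive to distant coordinates. Our main tool is to smooth the mediator by replacing its log-Laplace transform with the \emph{Moreau envelope} of that function. This bounds the sensitivity, and we show that it nearly preserves the mediator's independence properties. In the second step we show that every Lipschitz function of a Gaussian vector has nearly the same local statistics as a function of bounded range.

\paragraph{Related literature.}
The closest papers are \cite{HRT} and that of Peretz and Kraizberg \cite{PK}, who sharpen the quantitative relation between coordination and amenability. The general bounds in both concern functions of independent inputs. Mediators were introduced by Aumann \cite{Aumann}, and a large literature replaces them with unrestricted cheap talk \cite{Barany,Forges90}. That literature is concerned with incentives, whereas our concern is the distance that messages travel. Our no-signaling condition is a spatial form of belief invariance \cite{Forges06,Auletta}.

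In probability, a local mediator without types is a \emph{finitely dependent process}, and the outcome of a protocol is a \emph{block factor}. That the first class is larger was shown in increasingly strong forms in \cite{AGKV,BGM,HL}. Spinka \cite{Spinka} shows that on amenable transitive graphs (under a mild condition) invariant finitely dependent processes are finitary factors of i.i.d.\ processes. We know of no earlier approximation theorem that holds on all graphs of bounded degree. Our protocols, like the strategies in \cite{HRT}, may be tailored to the network, so we make no claim about equivariant factors.

In distributed computing, our two kinds of mediators correspond to the non-signaling and bounded-dependence models \cite{GKM,Akbari}, and a network known in advance corresponds to the supported model \cite{SS}. Constant-time quantum algorithms can solve problems that constant-time classical ones cannot \cite{BGK,LNR,FLS}; in these problems the whole output must be correct. For linear programs, non-signaling algorithms are known to have no advantage \cite{Balliu}. For combinatorial optimization, the quantum approximate optimization algorithm \cite{FGG} has been compared with particular classical local algorithms, with results in both directions \cite{Hastings,Apte}.

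We borrow several techniques. Adding Gaussian noise and studying the posterior mean is the starting point of stochastic localization \cite{Eldan,EMS}. Moreau envelopes are used in Langevin sampling to smooth a convex potential \cite{DMP}; here the convex function enters the potential with the opposite sign. That a slowly mixing chain still reaches a useful state of small Fisher information is the theme of \cite{LMRRW}. Our second step adapts the regularity lemma for Gaussian polynomials of De and Servedio \cite{DS} (see also \cite{HMP,CJones}) and the Malliavin--Stein method \cite{NP}.

\section{Model}

Let $G=(N,E)$ be a finite graph on $n$ agents, with all degrees at most $d$. We write $B_r(i)$ for the set of agents within distance $r$ of $i$. Agent $i$ has a private type $\theta_i$ and takes an action $a_i$, both in $\{1,\dots,q\}$. The types are independent, with arbitrary distributions. Complete information is the case in which they are constant.

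An \emph{outcome} is a joint distribution $\mu$ of types and actions. We think of it as a mediator who collects the types and recommends actions.

\begin{definition}
Let $r\ge1$. An outcome is \emph{$r$-no-signaling} if, for every $i$, the type $\theta_i$ is independent of $(\theta_{N\setminus\{i\}},a_{N\setminus B_r(i)})$. It is \emph{$r$-local} if, in addition, $(\theta_S,a_S)$ and $(\theta_{S'},a_{S'})$ are independent whenever the distance between the sets $S$ and $S'$ exceeds $2r$.
\end{definition}

With constant types, these are the $r$-local distributions of \cite[\S6]{HRT}.

\begin{definition}
An \emph{$R$-protocol} consists of independent random seeds $(Z_i)_{i\in N}$, independent of the types, and a rule for each $i$ that determines $a_i$ from $(\theta_j,Z_j)_{j\in B_R(i)}$. An \emph{$R$-protocol with a public signal} is a lottery over $R$-protocols, independent of the types.
\end{definition}

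An $R$-protocol is a strategy profile in a messaging game with radius of communication $R$: everyone sends their type and seed to all agents within that distance. Its outcome is $R$-local. With a public signal the outcome is still $R$-no-signaling.

We compare outcomes by what a typical agent sees around her. Let $\mu_S$ be the law of $(\theta_S,a_S)$, and set
\[
D_r(\mu,\mu')=\frac1n\sum_{i\in N}\tv\big(\mu_{B_r(i)},\mu'_{B_r(i)}\big).
\]
A \emph{local game} $u$ gives each agent a payoff $u_i\in[0,1]$ that depends on the types and actions in $B_r(i)$. Writing $u(\mu)=\frac1n\sum_i\E_\mu[u_i]$ for average welfare, we have
\begin{equation}\label{eq:dual}
D_r(\mu,\mu')=\max_u\,\big(u(\mu)-u(\mu')\big).
\end{equation}
Using the same $r$ for the mediator and for the game costs nothing, since both conditions on the mediator weaken as $r$ grows.

\subsection{Amenable and non-amenable graphs}

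Following \cite{HRT}, call $G$ \emph{$(\delta,R)$-amenable} if it can be partitioned into connected sets of radius at most $R$, with at most $\delta|E|$ edges between different sets. When $\delta$ is small, every outcome is easy to simulate. One member of each set collects its types and draws its actions from the correct conditional distribution. Errors occur only in the few balls $B_r(i)$ that meet two sets.

On a non-amenable graph, such as an expander, most balls may meet two sets. Moreover, some outcomes cannot be simulated at all. By \cite[Theorem 3]{HRT}, one example is the outcome in which everybody follows the same fair coin. Our results are of interest on these graphs.

\section{Simulating a mediator}

Our first main result is that locality is the only thing needed.

\begin{theorem}\label{thm:local}
For all $d,q,r$ and $\eps>0$ there is an $R$ with the following property. For every $r$-local outcome $\mu$ on a graph of maximum degree at most $d$, there is an $R$-protocol whose outcome $\mu'$ satisfies $D_r(\mu,\mu')\le\eps$.
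\end{theorem}

The common coin is no-signaling but not local. The next theorem shows that, up to a small error, such a coin is all that separates no-signaling mediators from communication.

\begin{theorem}\label{thm:public}
For all $d,q,r$ and $\eps>0$ there is an $R$ with the following property. For every $r$-no-signaling outcome $\mu$ on a graph of maximum degree at most $d$, there is an $R$-protocol with a public signal whose outcome $\mu'$ satisfies $D_r(\mu,\mu')\le\eps$.
\end{theorem}

Since protocols are themselves mediators, each theorem characterizes the local statistics that communication of bounded range can approach. The restriction to local statistics is needed: already on long cycles, the full joint distribution of a local outcome can be out of reach of every protocol of bounded radius \cite{LNR}.

In \S\ref{sec:lip} we add noise to the outcome, smooth its density, and run a Langevin diffusion from a well-chosen point. After a bounded time the state has nearly the right local statistics, and it is a Lipschitz function of the driving noise. We let actions move much faster than types. No-signaling then implies that each type evolves almost autonomously, which later allows us to plug in the true types. In \S\ref{sec:loc} we pass from Lipschitz functions to local ones. We combine the two steps in \S\ref{sec:proof}.

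For random vectors $A,A'$, let $\beta(A,A')$ be the supremum of $|\E f(A)-\E f(A')|$ over $1$-Lipschitz $f$ with values in $[0,1]$. It is at most the total variation distance, and at most $\E|A-A'|$ under any coupling. For families $A=(A_i)_{i\in N}$ we put
\[
\beta_r(A,A')=\frac1n\sum_i\beta\big(A_{B_r(i)},A'_{B_r(i)}\big).
\]

\subsection{Lipschitz representations}\label{sec:lip}

Give each agent two \emph{slots}, one for her type and one for her action, and identify $\{1,\dots,q\}$ with the standard basis of $\R^q$. The outcome $\mu$ is then the law of a vector $X=(X^\theta_i,X^a_i)_{i\in N}\in\R^{2qn}$, with a unit vector in every slot. Fix $t\ge2$ and let
\[
Y=tX+\sqrt t\,\Xi,
\]
where $\Xi$ is an independent standard Gaussian vector. A \emph{test} is a function $U(y)=\sum_iU_i(y_{B_r(i)})$, where each $U_i$ is smooth and compactly supported, takes values in $[0,1]$, and has gradient and Hessian of norm at most one.

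\begin{proposition}\label{prop:lip}
For all $d,q,r,t$ and $\eta>0$ there are $J$ and $L$ such that the following holds. Let $\mu$ be $r$-no-signaling and let $U$ be a test. Then there are a finite-dimensional standard Gaussian vector $(\gamma,\gamma')$, with $\gamma=(\gamma_i)_{i\in N}$ and $\gamma_i\in\R^J$, and a random vector $\hat Y\in\R^{2qn}$, such that each $\hat Y_i^\theta$ is an $L$-Lipschitz function of $\gamma_i$ alone, $\hat Y^a$ is an $L$-Lipschitz function of $(\gamma,\gamma')$, and
\begin{enumerate}
\item[(a)] $\E U(\hat Y)\ge \E U(Y)-\eta n$;
\item[(b)] $\frac1n\sum_i\beta(\hat Y_i^\theta,Y_i^\theta)\le\eta$;
\item[(c)] if $\mu$ is $r$-local, then $\beta_r(\hat Y,Y)\le\eta$.
\end{enumerate}
\end{proposition}

The rest of this subsection proves the proposition. The letter $C$ denotes constants that depend only on $d,q,r,t$.

Let $\phi(z)=\log\E e^{\langle z,X\rangle}$, and let $\pi_z(x)=\mu(x)e^{\langle z,x\rangle-\phi(z)}$. The measure $\pi_z$ has mean $\nabla\phi(z)$ and covariance $\nabla^2\phi(z)$. The density of $Y$ is proportional to $\exp(\phi(y)-|y|^2/2t)$. The trouble with this density is that $\nabla^2\phi$ may have eigenvalues of order $n$. We therefore fix $\lambda\in(0,1]$ and pass to the Moreau envelope
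\[
\psi(y)=\min_z\Big\{\phi(z)+\frac{|y-z|^2}{2\lambda}\Big\}.
\]
Write $z=z(y)$ for the minimizer, and put $m=\nabla\phi(z)$ and $\Sigma=\nabla^2\phi(z)$, both viewed as functions of $y$. Then $y=z+\lambda m$, and so $z(y)$ is smooth, with derivative $(I+\lambda\Sigma)^{-1}$. Hence
\[
\nabla\psi=m,\qquad 0\preceq\nabla^2\psi=\Sigma(I+\lambda\Sigma)^{-1}\preceq I/\lambda .
\]
Each slot of $\nabla\phi$ has norm at most one, so $\phi$ is $\sqrt{2n}$-Lipschitz and
\begin{equation}\label{eq:close}
\phi-\lambda n\le\psi\le\phi .
\end{equation}
The part of the covariance that the envelope discards is the positive semidefinite matrix
\[
\cD=\Sigma-\nabla^2\psi=\lambda\Sigma^2(I+\lambda\Sigma)^{-1}.
\]
Let $\nu$ be the probability density proportional to $\exp(\psi+\sqrt\lambda\,U-|y|^2/2t)$. Then
\[
\nabla\log\nu=b-y/t,\qquad\text{where } b=m+\sqrt\lambda\,\nabla U .
\]
Every slot of $b$ has norm at most $C$, and $b$ is $(C/\lambda)$-Lipschitz.

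Our first lemma shows that, whatever $\mu$ is, almost nothing is discarded at a typical point of $\nu$.

\begin{lemma}\label{lem:defect}
We have $\E_\nu|y|^2\le Cn$, $\ \E_\nu\tr\cD\le C\lambda^{1/4}n$, and $\E_\nu U\ge\E U(Y)-\sqrt\lambda\,n$.
\end{lemma}

\begin{proof}
Consider the convex function $p\mapsto\log\int\exp(\psi+\sqrt\lambda U-p|y|^2/2)\,dy$. By \eqref{eq:close} it is within $\sqrt\lambda\,n$ of
\[
\log\int e^{\phi-p|y|^2/2}\,dy=qn\log(2\pi/p)+n/p,
\]
whose second derivative is at most $Cn$ on $[1/2t,3/2t]$. Comparing difference quotients at $p=1/t$ with step $\pm\lambda^{1/4}/2t$, we find that the two derivatives there differ by at most $C\lambda^{1/4}n$. That is,
\begin{equation}\label{eq:second}
\big|\E_\nu|y|^2-2n(t^2+qt)\big|\le C\lambda^{1/4}n .
\end{equation}
Integration by parts against the vector field $m+y/t$ gives
\[
\E_\nu\Big[\Delta\psi+\frac{2qn}{t}+|m|^2-\frac{|y|^2}{t^2}+\sqrt\lambda\,\langle m+y/t,\nabla U\rangle\Big]=0 .
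\]
Since $|X|^2=2n$, we have $\tr\Sigma=2n-|m|^2$, and so $\tr\cD=2n-|m|^2-\Delta\psi$. Therefore
\[
\E_\nu\tr\cD=\frac{2n(t^2+qt)-\E_\nu|y|^2}{t^2}+\sqrt\lambda\,\E_\nu\langle m+y/t,\nabla U\rangle\le C\lambda^{1/4}n .
\]
Finally, by Jensen's inequality, \eqref{eq:close}, and Jensen's inequality again,
\[
\sqrt\lambda\,\E_\nu U\ge-\log\E_\nu e^{-\sqrt\lambda U}\ge\log\E e^{\sqrt\lambda U(Y)}-\lambda n\ge\sqrt\lambda\,\E U(Y)-\lambda n. \qedhere
\]
\end{proof}

The next lemma is the heart of the argument. It shows that the independence properties of $\mu$ pass to $\nu$, and indeed to every density that is nearly stationary for the Langevin diffusion of $\nu$. For a smooth positive probability density $\rho$ and a set of slots $B$, let
\[
e_B(\rho)=\E_\rho\big[\,|\nabla_B\log(\rho/\nu)|^2+\tr\cD_{BB}\,\big].
\]

\begin{lemma}\label{lem:indep}
Let $W\subseteq B$ be sets of slots with $|B|\le C$, such that $X_W$ is independent of $X_{B^c}$. Draw $y$ from $\rho$, and then $x$ from $\pi_{z(y)}$. Then the law of $(x_W,y_W,y_{B^c})$ is within total variation distance $C\sqrt{\lambda+e_B(\rho)}$ of the product of the law of $(X_W,Y_W)$ and the law of $y_{B^c}$.
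\end{lemma}

\begin{proof}
Put $\epsilon=\sqrt{\lambda+e_B(\rho)}$, and let $P(x,y)=\rho(y)\pi_{z(y)}(x)$ be the joint density. For $x$ in the support of $\mu$, differentiation gives
\[
\nabla_y\log P-(x-y/t)=\nabla\log(\rho/\nu)+\sqrt\lambda\,\nabla U-\lambda\Sigma(I+\lambda\Sigma)^{-1}(x-m).
\]
Given $y$, the last term is centered, with covariance $\lambda^2\Sigma^3(I+\lambda\Sigma)^{-2}\preceq\cD$. So the $B$-coordinates of the left side have mean square at most $C\epsilon^2$.

Now $x-y/t$ is the logarithmic gradient of the Gaussian density $\mathcal N(tx,tI)$. Let $\tilde P$ be obtained from $P$ by keeping $(x,y_{B^c})$ and redrawing $y_B$ from $\mathcal N(tx_B,tI)$. The Gaussian logarithmic Sobolev inequality \cite{BGL} bounds relative entropy by $t/2$ times relative Fisher information. Applying it conditionally on $(x,y_{B^c})$, and then Pinsker's inequality, we get
\begin{equation}\label{eq:redraw}
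\tv(P,\tilde P)\le C\epsilon .
\end{equation}

It remains to show that $x_W$ has nearly the law of $X_W$ and is nearly independent of $y_{B^c}$. Let $f(x_W)$ and $g(y_{B^c})$ be bounded by one, with $\E f(X_W)=0$. For every $z$, the independence assumption yields
\[
\E_{\pi_z}\big[f(x_W)e^{-\langle z_B,x_B\rangle}\big]=e^{-\phi(z)}\,\E\big[f(X_W)e^{\langle z_{B^c},X_{B^c}\rangle}\big]=0 .
\]
Hence $\E_P[fg\,e^{-\langle z_B,x_B\rangle}\mathbf 1_{\{|y_B|\le1\}}]=0$. As $|\langle z_B-y_B,x_B\rangle|\le\lambda|B|$, we can replace $z_B$ by $y_B$ at a cost of $C\lambda$. By \eqref{eq:redraw} we can then replace $P$ by $\tilde P$ at a cost of $C\epsilon$. But
\[
\E_{\tilde P}\big[e^{-\langle y_B,x_B\rangle}\mathbf 1_{\{|y_B|\le1\}}\,\big|\,x,y_{B^c}\big]
=e^{-t|B|/2}\,\mathbb P\big[|\sqrt t\,\Xi_B|\le1\big],
\]
which does not depend on $(x,y_{B^c})$ and is at least $1/C$. Thus $|\E_P[fg]|\le C\epsilon$. Letting $f$ range over the centered indicators of the $q^{|W|}$ values of $x_W$, we see that the law of $(x_W,y_{B^c})$ is within $C\epsilon$ of the required product. Together with \eqref{eq:redraw}, this proves the lemma.
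\end{proof}

We will use two choices of $(W,B)$ for each agent $i$.
\begin{enumerate}
\item[(I)] $W$ is the type slot of $i$, and $B$ consists of $W$ and the action slots of $B_r(i)$. The lemma applies because $\mu$ is no-signaling.
\item[(II)] $W$ and $B$ consist of all slots of $B_r(i)$ and of $B_{3r}(i)$, respectively. The lemma applies when $\mu$ is $r$-local.
\end{enumerate}
In either family, each slot lies in at most $C$ of the sets $B$.

We now introduce the dynamics. Fix $T,\Lambda\ge1$, and let $\Gamma$ be the diagonal matrix equal to $1$ on type slots and to $\Lambda$ on action slots. With $w$ a standard Brownian motion, let
\begin{equation}\label{eq:sde}
dy(s)=\Gamma\big(b(y(s))-y(s)/t\big)\,ds+\sqrt{2\Gamma}\,dw(s),\qquad y(0)\sim\nu .
\end{equation}
This process is stationary and reversible. Let $\rho_{v,s}$ be the density of $y(s)$ given $y(0)=v$, and let $\tau$ be independent and uniform on $[1,T+1]$. We compare the type slot of $i$ with the autonomous process
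\begin{equation}\label{eq:auto}
d\tilde y_i(s)=\big(m_i^0(\tilde y_i(s))-\tilde y_i(s)/t\big)\,ds+\sqrt2\,dw_i^\theta(s),\qquad\tilde y_i(0)=y_i^\theta(0).
\end{equation}
Here $m_i^0(v)=\E[X_i^\theta\mid Y_i^\theta=v]=\nabla\log\E e^{\langle v,X_i^\theta\rangle}$, which is $1$-Lipschitz.

\begin{lemma}\label{lem:dyn}
With $C_T$ depending only on $d,q,r,t,T$,
\begin{enumerate}
\item[(i)] $\E\int|\nabla\log(\rho_{y(0),\tau}/\nu)|^2\,\rho_{y(0),\tau}\le Cn/T$;
\item[(ii)] $\frac1n\sum_i\E|y_i^\theta(\tau)-\tilde y_i(\tau)|^2\le C_T(\lambda^{1/8}+\Lambda^{-1})$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:dyn}. Part (i) does not say that the diffusion mixes, which may take a very long time.

\begin{proof}[Proof of Proposition~\ref{prop:lip}]
Fix an integer $J_0$ and put $J=qJ_0$. Given a pair $(v,s)$, start \eqref{eq:sde} at $v$. Let $\gamma_i\in\R^J$ list the normalized increments of $w_i^\theta$ over $J_0$ equal subintervals of $[0,s]$, and let $\hat Y_i^\theta$ be the Euler approximation of $\tilde y_i(s)$ on this grid. By the standard error bound for the Euler scheme, its mean square error is at most $C_T(1+|v_i^\theta|^2)/J_0$. Let $\hat Y^a$ be the action part of the Euler approximation of $y(s)$ on a refinement of the grid, chosen so fine that the mean square error is at most $n/J_0$.

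An Euler scheme with an $L_0$-Lipschitz drift and noise coefficient of norm at most $\sqrt{2\Lambda}$ is a $\sqrt{2\Lambda s}\,e^{L_0s}$-Lipschitz function of the normalized increments, whatever the mesh and the dimension. Here $L_0\le C\Lambda/\lambda$. The coordinates of $\gamma$ are orthonormal linear functions of the fine increments, and we complete them to an orthonormal system $(\gamma,\gamma')$. This gives the Lipschitz properties, with $L$ depending only on $C,T,\lambda,\Lambda$.

Now take $(v,s)=(y(0),\tau)$ at random. By Lemma~\ref{lem:dyn}(ii) and Lemma~\ref{lem:defect},
\[
\tfrac1n\,\E|\hat Y-y(\tau)|^2\le C_T\big(\lambda^{1/8}+\Lambda^{-1}+J_0^{-1}\big).
\]
Since $y(\tau)$ has law $\nu$, Lemma~\ref{lem:defect} and Lemma~\ref{lem:dyn}(i) show that, in both families (I) and (II), the average over $i$ of $\E\,e_B(\rho_{y(0),\tau})$ is at most $C(T^{-1}+\lambda^{1/4})$.

Choose $T$ large, then $\lambda$ small, and then $\Lambda$ and $J_0$ large. By Lemma~\ref{lem:indep}, the left sides of (b) and (when $\mu$ is $r$-local) of (c), viewed as functions of $(v,s)$, then have expectation at most $\eta^2/4$. By Lemma~\ref{lem:defect}, the expectation of $U(\hat Y)$, including over $(v,s)$, is at least $\E U(Y)-\eta n/2$. Markov's inequality gives (b) and (c) outside a set of pairs of probability $\eta/2$. As $0\le U\le n$, some remaining pair also satisfies (a).
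\end{proof}

\subsection{Localization}\label{sec:loc}

Let $(\gamma,\gamma')$ be a standard Gaussian vector in a Euclidean space $H$, with $\gamma_i\in\R^J$ as above. The dimension of $H$ is arbitrary. Consider a class of random families $A=(A_i)_{i\in N}$, defined jointly with $\gamma$. We say that the class is \emph{simulable} if for every $\eta>0$ there is an $R$ such that each of its members satisfies
\[
\beta_r\big((\gamma,A),(\gamma,A')\big)\le\eta
\]
for some $A'$ in which $A_i'$ is a function of $(\gamma_j,Z_j)_{j\in B_R(i)}$. Here the $Z_j$ are independent seeds, independent of $\gamma$. The radius may depend on $\eta,d,r,J$ and on the bounds that define the class, but not on $G$ or $H$.

\begin{proposition}\label{prop:loc}
The class of $L$-Lipschitz functions $F=(F_i)_{i\in N}$ of $(\gamma,\gamma')$, with $F_i\in\R^q$, is simulable.
\end{proposition}

Note that $\gamma$ is kept exactly. We use two elementary facts about random vectors of bounded dimension and bounded second moment. First, if their characteristic functions are close on a large ball, then they are close in $\beta$; this is L\'evy's continuity theorem and tightness. Second, by truncation, closeness in $\beta$ to such a vector is preserved by polynomial maps of bounded degree and bounded coefficients. By Markov's inequality, both facts extend to the averaged distance $\beta_r$.

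We start with the linear case, which is proved in Appendix~\ref{app:gauss}.

\begin{lemma}\label{lem:gauss}
Fix $\ell$ and $K$. The class of families $A$ with $A_i\in\R^\ell$, such that $(\gamma,A)$ is a centered Gaussian vector and the covariance of $A$ has operator norm at most $K^2$, is simulable.
\end{lemma}

To reduce to this case we use the Wiener chaos expansion; see \cite[Chapter 2]{NP}. A symmetric tensor $p\in H^{\otimes k}$ defines a Hermite polynomial $I_k(p)$ in $(\gamma,\gamma')$. Different orders are orthogonal, and $\E[I_k(p)I_k(p')]=k!\langle p,p'\rangle$. Write $p\otimes_u p'$ for the contraction of $u$ indices, and $p\sot_up'$ for its symmetrization. Then
\begin{gather}
I_k(p)I_j(p')=\sum_{u=0}^{\min(j,k)}u!\binom ku\binom ju I_{k+j-2u}(p\sot_u p'),\label{eq:product}\\
\partial_hI_k(p)=kI_{k-1}(p\otimes_1h),\qquad
\E[I_k(p)\Phi]=\langle p,\E\nabla^k\Phi\rangle=\tfrac1k\E\langle\nabla I_k(p),\nabla\Phi\rangle,\label{eq:ibp}
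\end{gather}
for smooth $\Phi$ whose derivatives grow at most polynomially.

A \emph{field} of order $k\ge1$ is a family $p=(p_i)_{i\in N}$ of symmetric $k$-tensors. It is \emph{$K$-tame} if
\[
\sum_i\|p_i\otimes_jh\|^2\le K^2\|h\|^2\qquad\text{for all }1\le j\le k\text{ and }h\in H^{\otimes j}.
\]
Tameness says that no single source of randomness matters to many agents. The case $j=k$ shows that the Gram matrix of the $p_i$ has norm at most $K^2$, and in particular that $\|p_i\|\le K$.

Tameness is preserved, with a controlled constant, by sums and by multiplication by bounded scalars that depend on $i$. It has two further closure properties.
\begin{enumerate}
\item[(T1)] If $p$ is $K$-tame of order $k$ and $h_i$ are $u$-tensors of norm at most one, with $u<k$, then $(p_i\otimes_uh_i)_i$ is $K$-tame.
\item[(T2)] If $p$ and $p'$ are $K$-tame, then $(p_i\sot_up'_i)_i$ is $K^2$-tame, provided its order is positive.
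\end{enumerate}
The first holds because the norm of a contraction is at most the product of the norms. For the second, expand the symmetrization and contract with $h$. In each term some $j'\ge1$ indices of $h$ meet one of the factors, say $p_i$. Expanding the other indices of $h$ in an orthonormal basis shows that $\sum_i\|p_i\otimes_{j'}h\|^2\le K^2\|h\|^2$. What is left is a contraction with $p_i'$, which costs a factor of at most $K$.

\begin{lemma}\label{lem:tame}
Fix $k,\ell,K$. The class of families $A_i=(I_{k_1}(p_i^1),\dots,I_{k_\ell}(p_i^\ell))$, where $p^1,\dots,p^\ell$ are $K$-tame fields of orders $k_1,\dots,k_\ell\le k$, is simulable.
\end{lemma}

\begin{proof}
We use induction on $k$. The case $k=1$ is Lemma~\ref{lem:gauss}. Let $k\ge2$ and fix a small $\zeta>0$. In this proof $C$ depends on $d,r,J,k,\ell,K$, but not on $\zeta$. For a symmetric $k$-tensor $p$, let
\[
\sigma(p)=\max\big\{\langle p,f\otimes g\rangle:\ 1\le j<k,\ f\in H^{\otimes j},\ g\in H^{\otimes(k-j)},\ \|f\|=\|g\|=1\big\}.
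\]

\emph{Removing products.} We run a matching pursuit \cite{LJones} on the fields of order $k$. Choose $l_0$ with $\zeta^2\sum_{l\le l_0}1/l>\ell K^2$, and put $\vartheta=\zeta/\sqrt{l_0}$. In round $l=1,\dots,l_0$, agent $i$ looks at her current tensors of order $k$, and picks the one, $p$, with the largest value $s_{i,l}=\sigma(p)$. If $s_{i,l}<\vartheta$ she does nothing, and we set $c_{i,l}=0$. Otherwise we set $c_{i,l}=s_{i,l}$, and she replaces $p$ by $p-c_{i,l}\,f\sot_0g$, where $f,g$ attain the maximum.

The tensors $f,g$ are singular vectors: $f=(p\otimes_{k-j}g)/c_{i,l}$ and $g=(p\otimes_jf)/c_{i,l}$. So they are symmetric. We sort them into fields according to the round, the tensor picked and $j$, with zeros at the other agents. By (T1), (T2) and induction on $l$, these fields and the residual fields are tame, with constants that depend only on $\zeta,k,\ell,K$.

Each replacement lowers $\|p\|^2$ by at least $c_{i,l}^2$, so $\sum_lc_{i,l}^2\le\ell K^2$. By the choice of $l_0$ there is a round $l_*$ with $\frac1n\sum_ic_{i,l_*}^2\le\zeta^2/l_*$. Stop just before that round and write $s_i=s_{i,l_*}\le c_{i,l_*}+\vartheta$. Then
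\begin{equation}\label{eq:greedy}
\frac1n\sum_is_i\le\frac{2\zeta}{\sqrt{l_*}},\qquad\text{and}\qquad\sum_{l<l_*}c_{i,l}\le C\sqrt{l_*}\quad\text{for every }i.
\end{equation}
Let $P_i$ be the vector obtained by applying $I_k$ to the residual tensors of agent $i$. Let $Q_i$ consist of $I_k$ applied to what she removed from each tensor, together with the coordinates of $A_i$ of order less than $k$. Then $A_i$ is a fixed linear function of $(P_i,Q_i)$, and $\E|P_i|^2+\E|Q_i|^2\le C$.

\emph{The residual is nearly an independent Gaussian.} Fix $i$. Let $\bar P=I_k(\bar p)$ be a linear combination of the coordinates of $P_{B_r(i)}$, and $\bar Q$ one of the coordinates of $(\gamma,Q)_{B_r(i)}$, with coefficients bounded by some $M$. Put $\bar s=\sum_{i'\in B_r(i)}s_{i'}$. Then $\sigma(\bar p)\le C_M\bar s$, and by \eqref{eq:greedy}, $|\E[\bar P\bar Q]|\le C_M\sqrt{l_*}\,\bar s$.

For a symmetric tensor $p'$ of order $j\le k$, formulas \eqref{eq:product} and \eqref{eq:ibp} express $\frac1k\langle\nabla\bar P,\nabla I_j(p')\rangle$ as $\E[\bar PI_j(p')]$ plus a combination of the terms $I_{k+j-2u}(\bar p\sot_up')$ with $1\le u\le\min(j,k-1)$. Each of these has $L^2$ norm at most $C\sigma(\bar p)\|p'\|$. Let $\chi(w)=\E e^{\mathrm i(w\bar P+\bar Q)}$ for $w\in[0,1]$. By \eqref{eq:ibp},
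\[
\chi'(w)=-\E\Big[\tfrac1k\big\langle\nabla\bar P,\nabla(w\bar P+\bar Q)\big\rangle e^{\mathrm i(w\bar P+\bar Q)}\Big]
=-w\,\E[\bar P^2]\,\chi(w)+O\big(C_M\sqrt{l_*}\,\bar s\big).
\]
Hence $|\chi(1)-e^{-\E[\bar P^2]/2}\chi(0)|\le C_M\sqrt{l_*}\,\bar s$. By \eqref{eq:greedy}, this bound averages to at most $C_M\zeta$ over $i$. Let $V$ be a centered Gaussian family with the same covariance as $P$, independent of $(\gamma,\gamma')$. We have shown that $\beta_r((\gamma,Q,P),(\gamma,Q,V))$ tends to zero with $\zeta$, uniformly over the class.

\emph{Simulation.} Fix $\zeta$ accordingly. By \eqref{eq:product}, $I_k(f\sot_0g)$ equals $I_j(f)I_{k-j}(g)$ minus terms of lower order, whose kernels are constants or, by (T2), form tame fields. So $Q_i$ is a polynomial, of degree two and with bounded coefficients, in the values at $i$ of boundedly many tame fields of order less than $k$. By the induction hypothesis, $Q$ is simulable. Since the residual fields are tame, the covariance of $V$ has bounded norm. So Lemma~\ref{lem:gauss}, applied with $J=0$, simulates $V$ from fresh seeds. Together these simulate $(Q,V)$, and hence $A$.
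\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loc}]
Mollifying and centering, we may assume that $F$ is smooth with bounded derivatives and has mean zero. Consider one of the $q$ coordinates, and still call it $F_i$. Its chaos expansion is $F_i=\sum_{k\ge1}I_k(p_i^k)$, with $p_i^k=\E\nabla^kF_i/k!$. As $\sum_kk\,\E[I_k(p_i^k)^2]=\E|\nabla F_i|^2\le L^2$, the terms with $k>k_0$ have mean square at most $L^2/k_0$. By Lemma~\ref{lem:tame}, it suffices to show that $p^k$ is $2^{k/2}L$-tame.

Let $h$ be a symmetric $j$-tensor, and let $h_i'$ be symmetric $(k-j)$-tensors. Write $(\gamma,\gamma')=(\xi+\xi')/\sqrt2$, with $\xi,\xi'$ independent standard Gaussians. For an orthonormal basis $(e_c)$ of $H$, let $S_c=I_{j-1}(h\otimes_1e_c)$, evaluated at $\xi$, and let $S_i'=I_{k-j}(h_i')$, evaluated at $\xi'$. Applying \eqref{eq:ibp} in $\xi$ and in $\xi'$, we get
\[
k!\sum_i\langle p_i^k,h\otimes h_i'\rangle=2^{(k-1)/2}\,\E\sum_{i,c}S_i'\,(\partial_cF_i)\,S_c\le2^{(k-1)/2}L\sqrt{\E|S|^2\,\E|S'|^2}.
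\]
Here we used that the Jacobian of $F$ has operator norm at most $L$. Since $\E|S|^2=(j-1)!\,\|h\|^2$ and $\E|S'|^2=(k-j)!\sum_i\|h_i'\|^2$, the claim follows by taking $h'_i=p_i^k\otimes_jh$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:local} and~\ref{thm:public}}\label{sec:proof}

Let $\kappa=(d+1)^r$, so that $|B_r(i)|\le\kappa$, and put $\eta=\eps/(2\kappa+3)$. For $y\in\R^{2qn}$, let $[y]$ be the profile of types and actions that selects the largest coordinate in each slot.

We first turn games into tests. Fix a smooth $\omega\colon\R\to[0,1]$ that equals $1$ on $(-\infty,1/4]$ and vanishes on $[2/5,\infty)$. For a local game $u$, let
\[
U_i^u(y_{B_r(i)})=\sum_xu_i(x)\,\omega\big(|y_{B_r(i)}-tx|/t\big),
\]
where $x$ ranges over profiles on $B_r(i)$. The summands have disjoint supports. If $t$ is large enough, depending only on $d,q,r,\eta$, then $U^u=\sum_iU_i^u$ is a test, and
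\begin{equation}\label{eq:round}
U_i^u(y_{B_r(i)})\le u_i([y]),\qquad\E U_i^u(Y_{B_r(i)})\ge\E_\mu u_i-\eta .
\end{equation}

Let $U$ be a test, to be chosen below, and let $\hat Y$ be given by Proposition~\ref{prop:lip}. Apply Proposition~\ref{prop:loc} to $F=\hat Y^a$, with accuracy $\eta/\max(L,1)$. This yields a radius $R$, depending only on $d,q,r,\eps$, and a vector $Y'=(\hat Y^\theta,F')$ with $\beta_r(Y',\hat Y)\le\eta$. Here $F_i'$ is a function of $(\gamma_j,Z_j)_{j\in B_R(i)}$.

Write $[Y']=(\theta',a')$, and note that $\theta_i'$ is a function of $\gamma_i$. By (b) and the analogue of \eqref{eq:round} for one slot, the total variation distance between the laws of $\theta_i'$ and $\theta_i$ is at most $2\eta$ on average over $i$. Couple $\gamma_i$ with $\theta_i$ so that $\mathbb P[\theta_i'\ne\theta_i]$ equals this distance, independently for different agents. In our protocol, each agent $i$ uses private randomness to draw $\gamma_i$ from its conditional law given her true type, shares $(\gamma_i,Z_i)$ within distance $R$, and plays $a_i'$.

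Let $\mu'$ be the law of $(\theta,a')$. It is within $2\kappa\eta$ of the law of $[Y']$ in the distance $D_r$. So for every local game $u$,
\[
u(\mu')\ge\tfrac1n\E U^u(Y')-2\kappa\eta\ge\tfrac1n\E U^u(\hat Y)-(2\kappa+1)\eta .
\]
By \eqref{eq:round}, it follows that
\begin{equation}\label{eq:final}
u(\mu')\ge u(\mu)-\eps\qquad\text{whenever}\qquad\E U^u(\hat Y)\ge\E U^u(Y)-\eta n .
\end{equation}

If $\mu$ is $r$-local, take $U=0$. By (c), the condition in \eqref{eq:final} holds for all $u$ at once. By \eqref{eq:dual}, this proves Theorem~\ref{thm:local}.

If $\mu$ is only $r$-no-signaling, fix $u$ and take $U=U^u$. By (a) and \eqref{eq:final}, every local game $u$ has an $R$-protocol with $u(\mu')\ge u(\mu)-\eps$. The outcomes of $R$-protocols with a public signal form a polytope, spanned by the finitely many deterministic protocols, and the local games form a cube. By the minimax theorem, a single point of the polytope works for all $u$. By \eqref{eq:dual}, this proves Theorem~\ref{thm:public}. \qed

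\section{More on local mediators}

\subsection{Local correlated equilibria and amenability}

In the coordination game of \cite{HRT} there are no types and the actions are $\pm1$. A distribution is action-symmetric if it is invariant under reversing all actions. Its \emph{inefficiency} is twice the expected fraction of edges whose endpoints disagree. Let $h$ be the binary entropy function, in bits.

\begin{corollary}\label{cor:amenable}
For all $d,r$ and $\eta>0$ there is an $R$ with the following property. If a graph of maximum degree at most $d$ has an action-symmetric $r$-local distribution with inefficiency $\delta\le1/2$, then it is $(2h(\delta/2)+\eta,R)$-amenable.
\end{corollary}

\begin{proof}
We may discard isolated agents. Theorem~\ref{thm:local} gives an $R'$-protocol with inefficiency $\delta+O(d\eps)$ and $\frac1n\sum_i|\E a_i|\le2\eps$. Each agent can make her action exactly unbiased by a private randomization that changes it with probability $|\E a_i|/2$. The resulting inefficiency is $\delta'\le\delta+O(d\eps)$.

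Peretz and Kraizberg \cite[\S3]{PK} prove that if an $R'$-protocol with unbiased actions has inefficiency $\delta'\le1$, then the agents can be partitioned into sets, each contained in a ball of radius $R'$, by cutting at most $2h(\delta'/2)|E|$ edges. The connected components of these sets have radius at most $2R'$. It remains to take $\eps$ small, using the uniform continuity of $h$.
\end{proof}

This is the analogue of Theorem 2 of \cite{HRT} that is conjectured in their \S6, with a bound of order $\delta\log(1/\delta)$ and a larger radius. Combined with their Theorem 1, it shows that an efficient local correlated equilibrium can always be replaced by an efficient leader equilibrium.

\subsection{Teams and quantum devices}

When only welfare matters, no randomness is needed. A protocol with a public signal is a lottery over deterministic protocols, and one of them is at least as good as the average. So Theorem~\ref{thm:public} has the following consequence.

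\begin{corollary}\label{cor:team}
With $R$ as in Theorem~\ref{thm:public}, for every $r$-no-signaling outcome $\mu$ and every local game $u$ there is a deterministic $R$-protocol with average welfare at least $u(\mu)-\eps$.
\end{corollary}

Suppose that agents share an arbitrary quantum state, learn their types, exchange quantum messages with their neighbors for $r$ rounds, and then measure. The outcome is $r$-no-signaling, and it is $r$-local if the initial state is a product state \cite{GKM,Akbari}. Circuits of depth $r$ made of two-qubit gates are a special case, for any graph that contains an edge for each gate.

Thus, on a known graph of bounded degree with independent inputs, no quantum advantage of constant-depth circuits over all classical local rules survives when a constant fraction of the local constraints may be violated. For example, take a spin glass with independent, finitely valued couplings on any such graph. The expected energy reached by the quantum approximate optimization algorithm at depth $p$ is matched, up to $\eps n$, by a rule that sets each spin from the couplings within a distance independent of $n$. Nothing is assumed about girth or expansion.

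\section{Conclusion}

We have shown that the two natural notions of local correlation on a network lead to the same local statistics. The geometry of the network determines which outcomes are attainable, as in \cite{HRT}. It does not determine whether a local mediator is needed to attain them.

Our results leave three questions open. First, the radius $R$ is enormous, mostly because of the induction in Lemma~\ref{lem:tame}, and we do not give an efficient way to find the protocol. We do not know whether $R$ can be taken linear in $r$. Second, we simulate outcomes and not incentives. An agent in our protocol sees the seeds around her, which tell her more than a recommendation would. It would be interesting to implement local correlated equilibria of general games as approximate Nash equilibria of the messaging game, perhaps by secret sharing. Third, independence of the types is used to let each type evolve on its own, and we do not know to which correlated types the theorems extend.

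\appendix

\section{Proof of Lemma~\ref{lem:dyn}}\label{app:dyn}

(i) By de Bruijn's identity \cite{BGL}, the relative entropy $\mathrm{KL}(\rho_{v,s}\|\nu)$ decreases in $s$ at rate $\int|\Gamma^{1/2}\nabla\log(\rho_{v,s}/\nu)|^2\rho_{v,s}$. Since $\Gamma\succeq I$, the left side of (i) is at most $T^{-1}\E\,\mathrm{KL}(\rho_{y(0),1}\|\nu)$. As $\nu$ is the average of $\rho_{y(0),1}$, this expectation can only increase if we replace $\nu$ by the standard Gaussian density. Because $\E_\nu|y|^2\le Cn$, it therefore suffices to show that $\int\rho_{v,1}\log\rho_{v,1}\le Cn$ for every $v$.

Modify \eqref{eq:sde} by removing the drift $\Gamma b$ from the type slots during $[0,1]$, and from the action slots during $[1-1/\Lambda,1]$. Let $\rho'$ be the density at time one of the modified process, started at $v$. By Girsanov's theorem and the bound on the slots of $b$,
\[
\mathrm{KL}(\rho_{v,1}\|\rho')\le Cn+Cn\Lambda\cdot\Lambda^{-1}\le Cn .
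\]
In the modified process, the type coordinates at time one are independent Gaussians of variance $t(1-e^{-2/t})\ge1$. Given these and the state at time $1-1/\Lambda$, so are the action coordinates. Hence $\rho'\le1$, and $\int\rho_{v,1}\log\rho_{v,1}\le\mathrm{KL}(\rho_{v,1}\|\rho')\le Cn$.

\medskip

(ii) Fix $i$, and let $(W,B)$ be as in (I). The drifts of $y_i^\theta$ and $\tilde y_i$ differ by the bounded function $g_i(y)=b_W(y)-m_i^0(y_W)$. Let $\mathcal G$ be generated by $(y_W,y_{B^c})$, that is, by everything except the action slots of $B_r(i)$. Write $g_i=g_i'+g_i''$, where $g_i''=\E_\nu[g_i\mid\mathcal G]$.

We first show that $g_i''$ is small. Take $\rho=\nu$ in Lemma~\ref{lem:indep}, and recall that $m_W=\E[x_W\mid y]$. For every $\mathcal G$-measurable vector $f$ with $|f|\le1$,
\[
\E_\nu\langle f,g_i\rangle=\E\langle f,x_W-m_i^0(y_W)\rangle+O(C\sqrt\lambda).
\]
Under the product law of Lemma~\ref{lem:indep}, the expectation on the right vanishes. So $\E_\nu|g_i''|\le C\sqrt{\lambda+e_B(\nu)}$. Since $g_i''$ is bounded, Lemma~\ref{lem:defect} gives
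\begin{equation}\label{eq:slow}
\frac1n\sum_i\E_\nu|g_i''|^2\le C\lambda^{1/8}.
\end{equation}

Next, we show that $g_i'$ averages out quickly, by the argument of Kipnis and Varadhan \cite{KV}. Given $\mathcal G$, the remaining coordinates have density proportional to $\exp(\Psi(v)-|v|^2/2t)$, in dimension at most $C$, where $\Psi$ is $C$-Lipschitz. Convolving $\Psi$ with a wide enough Gaussian changes it by at most $C$ and makes its Hessian at most $I/2t$. By the Bakry--\'Emery criterion and the stability of Poincar\'e inequalities under bounded perturbations \cite{BGL}, this conditional law has Poincar\'e constant at most $C$.

The Dirichlet form of \eqref{eq:sde} is $\mathcal E(f)=\E_\nu|\Gamma^{1/2}\nabla f|^2$, and $\Gamma=\Lambda$ on the action slots. So every coordinate $g$ of $g_i'$ satisfies
\[
\E_\nu[gf]^2=\E_\nu\big[g\,(f-\E_\nu[f\mid\mathcal G])\big]^2\le C\,\mathcal E(f)/\Lambda
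\]
for all $f$ in the domain of $\mathcal E$. By the spectral theorem, the autocovariance $\E[g(y(0))g(y(s))]$ is nonnegative and has integral at most $C/\Lambda$ over $s\ge0$. Therefore
\begin{equation}\label{eq:fast}
\E\Big|\int_0^sg_i'(y(s'))\,ds'\Big|^2\le Cs/\Lambda .
\end{equation}

Finally, the drift in \eqref{eq:auto} is $2$-Lipschitz, and the two processes share their noise and starting point. Gr\"onwall's inequality in $L^2$ gives, for $s\le T+1$,
\[
\|y_i^\theta(s)-\tilde y_i(s)\|_{L^2}\le e^{2(T+1)}\sup_{s''\le T+1}\Big\|\int_0^{s''}g_i(y(s'))\,ds'\Big\|_{L^2}.
\]
The claim now follows from stationarity, \eqref{eq:slow} and \eqref{eq:fast}. \qed

\section{Proof of Lemma~\ref{lem:gauss}}\label{app:gauss}

Let $M_*$ be the covariance matrix of $(\gamma,A)$. It satisfies $0\preceq M_*\preceq cI$, with $c=2(1+K^2)$. We use the norm $\|M\|_2^2=\frac1n\tr M^\top M$. We say that a matrix has \emph{range} $\varrho$ if its entries vanish between agents at distance greater than $\varrho$.

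Let $\mathcal A$ be the affine space of symmetric matrices that agree with $M_*$ on the whole $\gamma\gamma$ block, and on all entries between agents at distance at most $2r$. Let $\mathcal B=\{M:0\preceq M\preceq cI\}$. The projection $\Pi_{\mathcal A}$ overwrites the specified entries. The projection $\Pi_{\mathcal B}$ applies the function $\min(\max(x,0),c)$ to the eigenvalues. Put $M_0=0$ and $M_{k+1}=\Pi_{\mathcal B}\Pi_{\mathcal A}M_k$. Since $M_*\in\mathcal A\cap\mathcal B$,
\[
\|M_{k+1}-M_*\|_2^2\le\|\Pi_{\mathcal A}M_k-M_*\|_2^2=\|M_k-M_*\|_2^2-\operatorname{dist}(M_k,\mathcal A)^2 .
\]
So, given $\zeta\in(0,1)$, we have $\operatorname{dist}(M_k,\mathcal A)\le\zeta$ for some $1\le k\le k_0$, where $k_0$ depends only on $\zeta,c,J,\ell$.

We now make the iteration local. If $\|M\|_{\mathrm{op}}\le c+1$, then $\|\Pi_{\mathcal A}M\|_{\mathrm{op}}\le c'$, for a constant $c'$ depending only on $c,d,r,J,\ell$. Indeed, apart from replacing the $\gamma\gamma$ block by the identity, we change boundedly many entries in each row, each by a bounded amount. Choose a polynomial $f$ such that $f^2$ is within $\zeta/(k_0\sqrt{J+\ell})$ of $\min(\max(x,0),c)$ on $[-c',c']$, and run the same iteration with $f^2$ in place of $\Pi_{\mathcal B}$. Both projections are nonexpansive, so the $k$th iterate moves by at most $\zeta$. This iterate has the form $S^2$, where $S$ is symmetric, $\|S\|_{\mathrm{op}}^2\le c+1$, and the range of $S$ is bounded in terms of $r$, $k_0$ and $\deg f$. Moreover, $\operatorname{dist}(S^2,\mathcal A)\le2\zeta$.

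Let $S_1$ and $S_2$ be the rows of $S$ that correspond to $\gamma$ and to $A$, so that $\|S_1S_1^\top-I\|_2\le2\zeta$. With independent standard Gaussian seeds $Z_j\in\R^{J+\ell}$, define
\[
A'=S_2\big(S_1^\top\gamma+(I-S_1^\top S_1)Z\big).
\]
This is a function of bounded range, and
\[
\operatorname{Cov}(A',\gamma)=S_2S_1^\top,\qquad
\operatorname{Cov}(A')=S_2S_2^\top+S_2S_1^\top(S_1S_1^\top-I)S_1S_2^\top .
\]
Hence the covariance of $(\gamma,A')$ is within $O_c(\zeta)$ of $\mathcal A$. On a typical ball $B_r(i)$, the centered Gaussian vectors $(\gamma,A)$ and $(\gamma,A')$ therefore have nearly the same covariance. So their distance $\beta_r$ tends to zero with $\zeta$, uniformly over the class. \qed

\end{document}
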